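\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\YES}{\ensuremath{\mathsf{YES}}}
\newcommand{\NO}{\ensuremath{\mathsf{NO}}}
\newcommand{\Bad}{\ensuremath{\mathsf{Bad}}}
\newcommand{\WEVAL}{\ensuremath{\mathsf{WEVAL}}}
\newcommand{\CE}{\textsf{COND-EVAL}}
\newcommand{\Alg}{\mathcal{A}}
\DeclareMathOperator{\lev}{lev}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Superlinear Lower Bound on Randomized\\ Submodular Function Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In submodular function minimization, an algorithm may evaluate an unknown submodular function on any subsets of an $n$-element ground set, and must find a minimizer. It is known that $O(n^2\log n)$ queries suffice [Jiang, JACM 2022] and that deterministic algorithms need $\Omega(n\log n)$ queries [CGJS, FOCS 2022]. These results leave open whether a randomized algorithm can succeed with $O(n)$ queries.

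We show that it cannot: randomized algorithms need $\Omega(n\log n)$ queries, even when the values are integers of $O(\log^2 n)$ bits. For integer values bounded by $n^3$, they need $\Omega(n\sqrt{\log n})$ queries. The proof adapts decision tree sparsification, which Chakraborty, Chakraborty and Kumar introduced for conditional sampling, to oracles that return exact numbers. As a second application, we prove the conjecture of Chakraborty, Kumar and Meel on support size estimation with conditional samples and exact probabilities.
\end{abstract}

\section{Introduction}

Submodular functions describe diminishing returns. Graph cuts, matroid ranks and joint entropies are all submodular, and so submodular function minimization (SFM) contains many basic problems of combinatorial optimization. A function on the subsets of an $n$-element set is too large to write down. It is therefore accessed through an evaluation oracle, and the natural measure of cost is the number of queries.

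Polynomially many queries have been known to suffice since the work of Gr\"otschel, Lov\'asz and Schrijver~\cite{GLS}, and the bound now stands at $O(n^2\log n)$~\cite{Jiang}. Lower bounds have come slowly. For deterministic algorithms, Harvey~\cite{Harvey} proved a bound of $n$, and Graur, Pollner, Ramaswamy and Weinberg~\cite{GPRW} raised it to $2n$. Chakrabarty, Graur, Jiang and Sidford (CGJS)~\cite{CGJS} then obtained the first superlinear bound, $\Omega(n\log n)$. Their adversary builds the function in response to the queries, so the proof does not apply to randomized algorithms. For those, the best lower bound we know of is $\Omega(n)$ (see~\cite{CLSW}).

One obstacle is the size of an answer. A minimizer takes $n$ bits to describe, whereas a single exact value may contain arbitrarily many. Counting the leaves of the decision tree therefore gives nothing.

Chakraborty, Chakraborty and Kumar (CCK)~\cite{CCK} overcame a similar obstacle in distribution testing. They replaced the oracle by a weaker one, for which most of the branching of the decision tree is plain randomness, and took a union bound over the branching that remains. We carry this idea over to exact evaluation.

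\subsection{Our Lower Bound Results on Submodular Function Minimization}

Our bounds hold already for deciding whether the minimum is $0$ or $-1$ (Definition~\ref{def:sfm}).

\begin{theorem}\label{thm:main}
Every randomized algorithm for SFM on $n$ elements makes $\Omega(n\log n)$ evaluation queries. This holds even if the values are integers of $O(\log^2 n)$ bits.
\end{theorem}

The functions of CGJS have exponentially large values once they are scaled to integers. We know of no earlier superlinear bound for polynomially bounded values, even against deterministic algorithms. Our construction gives one.

\begin{theorem}\label{thm:range}
Let $M\ge n^3$. Every randomized algorithm for SFM on $n$ elements, restricted to functions with values in $\{-1,0,\dots,M\}$, makes $\Omega\big(n\cdot\min\{\sqrt{\log M},\log n\}\big)$ evaluation queries.
\end{theorem}

\subsection{Our Lower Bound Result on Sampling with Exact Probabilities}

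The \CE\ oracle returns a conditional sample along with exact probabilities (Definition~\ref{def:ce}). Chakraborty, Kumar and Meel (CKM)~\cite{CKM} proved that estimating the support size within a factor $1+\epsilon$ takes $\Omega\big(\log\log\log n+\frac{1}{\epsilon^2\log(1/\epsilon)}\big)$ such queries. They conjectured that the first term can be replaced by $\log\log n$~\cite[Conjecture 1]{CKM}. The next theorem, together with their second term, proves the conjecture.

\begin{theorem}\label{thm:support}
Every randomized algorithm that estimates the support size of a distribution on $[n]$ within a factor $2$, with probability at least $2/3$, makes $\Omega(\log\log n)$ \CE\ queries.
\end{theorem}

This is tight, since $O(\log\log n+1/\epsilon^2)$ queries suffice~\cite{FJOPS}.

\subsection{Related Work}

For integer values bounded by $M$, SFM can be solved with $O(n^2\log(nM))$ queries~\cite{LSW}, and with $\tilde O(nM^2)$ queries by a randomized algorithm~\cite{ALS}. A separate line of work bounds the number of adaptive rounds from below~\cite{BS,CChK,CGJS}. Those bounds cover randomized algorithms, but they are sublinear in $n$ and give no superlinear bound on the number of queries.

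Our instances borrow two devices. From~\cite{GPRW} we take a hidden chain of sets whose values can be lowered one at a time, which forces the algorithm to find the chain. From CGJS we take layers of rapidly decreasing magnitude, each concealing the layers below it. Our treatment of adaptive Gaussian measurements is standard in adaptive sensing~\cite{ACD,PW}. The new ingredients are the splitting of the chain by signs of Gaussian weights and the sparsification in Section~\ref{sec:sparse}.

For support size estimation, the lower bounds of CCK and the $\Omega(\log\log n)$ bound of CKM concern oracles that do not reveal the exact mass of the queried set. The same is true of the bound on mass estimation by Adar, Fischer and Levi~\cite{AFL}. We follow CKM in using random, rapidly decreasing masses on an initial segment of $[n]$.

\paragraph{Organisation of the paper.} Section~\ref{sec:prelim} gives the definitions and one fact about Gaussian vectors, and Section~\ref{sec:overview} outlines the argument. Sections~\ref{sec:main}, \ref{sec:range} and~\ref{sec:support} prove the three theorems in order. Section~\ref{sec:conclusion} discusses what remains open.

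\section{Notations and Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $n$ is sufficiently large. The ground set is $V=[n]$. For $a\in\R^V$ we write $a(S)=\sum_{v\in S}a_v$. Two sets are \emph{comparable} if one contains the other. The \emph{interval} $[A,B]$ is the family of sets $S$ with $A\subseteq S\subseteq B$. For $f:2^V\to\R$, let
\[
\Delta_f(S,T)=f(S)+f(T)-f(S\cap T)-f(S\cup T).
\]
The function $f$ is \emph{submodular} if $\Delta_f(S,T)\ge0$ for all $S,T$. Comparable pairs give $\Delta_f(S,T)=0$, so only incomparable pairs need to be checked.

\begin{definition}[SFM]\label{def:sfm}
Given an oracle that returns $f(S)$ on query $S$, where $f$ is submodular and integer-valued, decide with probability at least $2/3$ whether
\begin{itemize}
\item \YES: $\min_S f(S)=-1$, or
\item \NO: $\min_S f(S)=0$.
\end{itemize}
\end{definition}
An algorithm that finds a minimizer solves this problem with one more query.

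\begin{definition}[\CE\ Query Model~\cite{CKM}]\label{def:ce}
Let $D$ be a distribution on $[n]$. On query $S\subseteq[n]$, the oracle reports failure if $D(S)=0$. Otherwise it draws $i\in S$ with probability $D(i)/D(S)$ and returns $i$, $D(i)$ and $D(i)/D(S)$.
\end{definition}

\subsection*{Guessing the Signs of a Gaussian Vector}

A \emph{measurement} of $\xi\in\R^N$ returns $\langle a,\xi\rangle$ for a chosen vector $a$. A vector $s\in\{-1,0,1\}^N$ is a \emph{correct guess} for $\xi$ if it has at least $N/2$ nonzero entries and $s_i\xi_i\ge 0$ for all $i$.

\begin{lemma}\label{lem:gauss}
Let $\xi$ be a standard Gaussian vector in $\R^N$. A deterministic procedure that makes at most $q<N$ adaptive measurements outputs a correct guess with probability at most $2^{q+2}e^{-N/4096}$.
\end{lemma}

\begin{proof}
Treat the output $s$ as one more measurement. By Gram--Schmidt and padding, we may assume that the procedure measures along $q+1$ adaptively chosen orthonormal vectors whose span contains $s$. Given the first $t$ answers, the component of $\xi$ orthogonal to the first $t$ vectors is still standard Gaussian on that subspace. Hence the answers are independent standard Gaussians. Their sum of squares $Z$ satisfies $\E[e^{Z/4}]=2^{(q+1)/2}$, and Cauchy--Schwarz gives $\langle s,\xi\rangle\le\sqrt{NZ}$.

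We have $\Pr[|\xi_i|<1/8]\le1/10$. By Hoeffding's inequality, at most $N/4$ entries are this small, except with probability $e^{-N/25}$. In that case a correct guess has $\langle s,\xi\rangle\ge N/32$, and so $Z\ge N/1024$. By Markov's inequality, the probability of a correct guess is at most $e^{-N/25}+2^{(q+1)/2}e^{-N/4096}$.
\end{proof}

\section{Technical Overview}\label{sec:overview}

\subsection{Previous Approach}

The functions of CGJS have $n/2$ layers. Each layer hides one element that belongs to the minimizer and one that does not, and a query sees only the first layer that it gets wrong. While many elements remain, some two of them have been treated alike by the last $\Omega(\log n)$ queries. The adversary makes these two the next layer.

There is reason to doubt that such an argument extends to a random instance. In a closely related hidden permutation game, the deterministic complexity is $\Theta(n\log n)$, but the randomized complexity is only $\Theta(n\log\log n)$~\cite{AADDLM}. With so many layers, the index of the first wrong layer can carry many bits.

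\subsection{High-level framework}

\subsubsection*{On our \YES\ and \NO\ instances}
Every element receives a random label of $d\approx\frac12\log n$ bits. Sorting by label defines a chain of about $\sqrt n$ sets. The \NO\ function is nonnegative and vanishes on the chain. A \YES\ function differs from it on a single set of the chain. A correct algorithm must therefore query much of the chain, and in doing so it learns $\Omega(nd)$ label bits.

The chain is built by halving, in $d$ levels. The value of a set $S$ depends on the first level $j$ at which $S$ is incomparable with a set of the chain. Submodularity forces this value to have a slope that reveals the $j$-th label bits. We give the slope Gaussian magnitudes, so that the label bits are the signs of a Gaussian vector $\xi\in\R^{nd}$. An answer then consists of a level and one measurement of $\xi$.

\subsubsection*{Decision tree sparsification using \WEVAL\ queries}
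CCK split the answer to a conditional query into a part with many outcomes and a part with few. Under their weaker oracle, the first part has a known distribution and need not be counted as branching. We split our answers in the same way.

Our weaker oracle, \WEVAL, reads the levels from an advice word that is fixed before the input is drawn. Under this oracle, the new part of each numerical answer is a standard Gaussian, and Lemma~\ref{lem:gauss} handles all of these outcomes at once. The union bound then runs only over advice words. Unlike CCK, we do not compare the two oracles in total variation. We show that every true run is reproduced exactly by some word.

Listing the levels of $q$ queries would take $(d+1)^q$ words and lose a factor $\log\log n$. We avoid this loss by recording only the comparisons with the chain that succeed without being implied by earlier ones. Any run has $O(nd)$ of these, which leaves about $\binom{O(nd)}{q}$ words.

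\subsection{Applying the technique to exact probabilities}
For Theorem~\ref{thm:support}, we apply Gaussian elimination to the queried sets. The new part of each answer is then either zero or close to a fresh uniform number. Once these numbers are regarded as the algorithm's own coins, its decision tree is binary.

\subsection{Corollary to approximate minimization}
Dividing the functions of Theorem~\ref{thm:range} by $M=\lfloor 1/(3\epsilon)\rfloor$ gives the following.
\begin{corollary}
For $\epsilon\le 1/(3n^3)$, minimizing a submodular function $f:2^{[n]}\to[-1,1]$ to additive error $\epsilon$, with probability at least $2/3$, takes $\Omega\big(n\cdot\min\{\sqrt{\log(1/\epsilon)},\log n\}\big)$ queries.
\end{corollary}

\section{$\Omega(n\log n)$ lower bound for Submodular Function Minimization}\label{sec:main}

We first define the instances and the event \Bad. We then derive Theorem~\ref{thm:main} from two lemmas: the instances are submodular (Lemma~\ref{lem:sub}), and \Bad\ is unlikely (Lemma~\ref{lem:bad}). These are proved in Sections~\ref{sec:sub} and~\ref{sec:sparse}.

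\subsection{The \YES\ and \NO\ instances}

Fix
\[
d=\lfloor\tfrac12\log n\rfloor,\qquad K=2^d\le\sqrt n,\qquad N=nd,\qquad M_j=n^{5(d+1-j)}\quad(1\le j\le d+1).
\]
An instance is generated as follows.
\begin{enumerate}
\item Draw $\xi=(\xi_1,\dots,\xi_d)$, where the $\xi_j$ are independent standard Gaussian vectors in $\R^V$.
\item The \emph{label} $\ell(v)\in\{0,\dots,K-1\}$ of $v$ is the $d$-bit number whose $j$-th most significant bit is $1$ exactly when $\xi_{j,v}>0$. For $0\le x\le K$, let
\[
P_x=\{v:\ell(v)<x\}.
\]
Thus $\emptyset=P_0\subseteq P_1\subseteq\dots\subseteq P_K=V$.
\item The \emph{level} $\lev(S)$ of a set $S$ is the least $j\in[d]$ such that $S$ is incomparable with $P_x$ for some multiple $x$ of $2^{d-j}$. If there is no such $j$, then $\lev(S)=d+1$.
\item The \NO\ instance is
\begin{equation}\label{eq:f}
f_\xi(S)=\begin{cases}
\big\lfloor M_j\,(4n^2+\xi_j(S))\big\rfloor-|S|^2 & \text{if }\lev(S)=j\le d,\\
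0&\text{if }\lev(S)=d+1.
\end{cases}
\end{equation}
\item For $0\le x\le K$, the \YES\ instance $f_\xi^x$ equals $-1$ at $P_x$ and agrees with $f_\xi$ elsewhere.
\end{enumerate}

Call $\xi$ \emph{typical} if $n^{-2}\le|\xi_{j,v}|\le n$ for all $j$ and $v$. By a union bound, this fails with probability at most $2N/n^2=o(1)$.

\begin{lemma}\label{lem:sub}
Let $\xi$ be typical and $f=f_\xi$.
\begin{enumerate}
\item $0\le f\le 5n^{5d+2}$, and $f(P_x)=0$ for every $x$.
\item If $S,T$ are incomparable, then $\Delta_f(S,T)\ge0$. If moreover one of them is some $P_x$, then $\Delta_f(S,T)\ge1$.
\end{enumerate}
Consequently, $f_\xi$ is submodular with minimum $0$, and each $f^x_\xi$ is submodular with minimum $-1$.
\end{lemma}

\subsection{The \Bad\ Event}

A run on $f_\xi$ \emph{locates} an element $v$ if it queries both $P_{\ell(v)}$ and $P_{\ell(v)+1}$.

\begin{definition}
For a deterministic algorithm $\Alg$, the event $\Bad(\Alg,\xi)$ is that the run of $\Alg$ on $f_\xi$ locates at least $n/2$ elements.
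\end{definition}

From now on, $\delta=10^{-6}$. In the next lemma, $\xi$ is not conditioned to be typical.

\begin{lemma}\label{lem:bad}
If $\Alg$ is deterministic and makes at most $\delta N$ queries, then $\Pr_\xi[\Bad(\Alg,\xi)]\le e^{-N/10^4}$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}

A \emph{chain finder} is a randomized algorithm that, for every typical $\xi$ and every $0\le x\le K$, queries $P_x$ with probability at least $0.9$ when it is run on $f_\xi$.

\begin{lemma}\label{lem:finder}
If $\xi$ is Gaussian conditioned on being typical, then every chain finder makes at least $\delta N/4$ queries in expectation.
\end{lemma}

\begin{proof}
Each element is located with probability at least $0.8$, so the expected number of located elements is at least $0.8n$. Hence at least $n/2$ elements are located with probability at least $0.3$.

Now fix the coins and stop the algorithm after $\lfloor\delta N\rfloor$ queries. By Lemma~\ref{lem:bad}, the stopped run locates $n/2$ elements with probability $o(1)$. Conditioning on typicality at most doubles this probability. So the chain finder makes more than $\delta N$ queries with probability at least $0.3-o(1)\ge1/4$.
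\end{proof}

Suppose that an algorithm solves SFM with $q$ queries, and fix a typical $\xi$ and an index $x$. By Lemma~\ref{lem:sub}, it answers \YES\ with probability at least $2/3$ on $f_\xi^x$ and at most $1/3$ on $f_\xi$. With the same coins, the two runs coincide unless $P_x$ is queried. So the run on $f_\xi$ queries $P_x$ with probability at least $1/3$.

Since $(2/3)^6<0.1$, six independent runs form a chain finder. Lemma~\ref{lem:finder} gives $6q\ge\delta N/4=\Omega(n\log n)$. The values have $O(d\log n)=O(\log^2n)$ bits. This proves Theorem~\ref{thm:main}.

\subsection{Proof of Lemma~\ref{lem:sub}}\label{sec:sub}

Since $\xi$ is typical, $|\xi_j(X)|\le n^2$ for every set $X$. Therefore
\begin{equation}\label{eq:size}
0\le f(X)\le 5n^2M_{\lev(X)}.
\end{equation}
Each $P_x$ has level $d+1$, and the first item follows.

Let $S,T$ be incomparable, and let $j=\lev(S)\le\lev(T)$. The sets comparable with a fixed set are closed under union and intersection. So if $j=d+1$, then all four sets $S,T,S\cap T,S\cup T$ have level $d+1$, and $\Delta_f(S,T)=0$. In this case neither $S$ nor $T$ is a $P_x$, since the other one would then have level at most $d$. It remains to prove that $\Delta_f(S,T)\ge1$ whenever $j\le d$.

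A set of level at least $j$ lies in $[P_a,P_b]$ for some consecutive multiples $a<b$ of $2^{d-j+1}$. Sets taken from two different such intervals are comparable. Hence all four sets lie in one interval $[P_a,P_b]$. Let $P=P_{(a+b)/2}$. By the definition of the labels,
\begin{equation}\label{eq:signs}
\xi_{j,v}\le-n^{-2}\ \text{ for }v\in P\setminus P_a,\qquad\qquad \xi_{j,v}\ge n^{-2}\ \text{ for }v\in P_b\setminus P.
\end{equation}
Say that $X\in[P_a,P_b]$ \emph{crosses} if it is incomparable with $P$. A crossing set has level $j$, and every other set of the interval has a larger level. In particular, $S$ crosses.

\paragraph{All four sets cross.} The affine terms in~\eqref{eq:f} cancel in $\Delta_f(S,T)$. Rounding contributes more than $-2$, and the quadratic terms contribute $2|S\setminus T|\,|T\setminus S|\ge2$. So the integer $\Delta_f(S,T)$ is at least $1$.

\paragraph{Some set does not cross.} Let $h(X)=4n^2+\xi_j(X)\in[3n^2,5n^2]$ if $X$ crosses, and $h(X)=0$ otherwise. We claim that $\Delta_h(S,T)\ge n^{-2}$.
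\begin{enumerate}
\item Suppose that $T$ crosses. At most one of $S\cap T$ and $S\cup T$ crosses, so $\Delta_h(S,T)\ge6n^2-5n^2$.
\item Suppose that $T\subseteq P$. Then $S\cap T$ does not cross. If $S\cup T$ does not cross either, then $\Delta_h(S,T)=h(S)\ge3n^2$. Otherwise $\Delta_h(S,T)=-\xi_j(T\setminus S)$. This is at least $n^{-2}$ by~\eqref{eq:signs}, because $T\setminus S$ is a nonempty subset of $P\setminus P_a$.
\item Suppose that $T\supseteq P$. Then $S\cup T$ does not cross. If $S\cap T$ does not cross either, then $\Delta_h(S,T)\ge3n^2$. Otherwise $\Delta_h(S,T)=\xi_j(S\setminus T)\ge n^{-2}$, because $S\setminus T$ is a nonempty subset of $P_b\setminus P$.
\end{enumerate}
Every $X$ in the interval satisfies $|f(X)-M_jh(X)|\le5n^2M_{j+1}$. Indeed, the difference is at most $n^2+1$ if $X$ crosses, and~\eqref{eq:size} applies if it does not. Hence
\[
\Delta_f(S,T)\ \ge\ M_jn^{-2}-20n^2M_{j+1}\ =\ M_{j+1}(n^3-20n^2)\ \ge\ 1.
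\]
This proves the second item.

Finally, for incomparable $S,T$, lowering the value at $P_x$ by $1$ decreases $\Delta_f(S,T)$ only when $P_x\in\{S,T\}$, and then by exactly $1$. So $f^x_\xi$ is submodular.\qed

\subsection{Proof of Lemma~\ref{lem:bad}}\label{sec:sparse}

We may assume that $\Alg$ makes exactly $q=\lfloor\delta N\rfloor$ queries on every sequence of integer answers, whether or not that sequence comes from an instance. Let $p_x=|P_x|$.

\subsubsection{Computing the level by binary search}

The following \emph{walk} computes $\lev(S)$. Start with $(a,b)=(0,K)$. In step $j=1,\dots,d$, let $x=(a+b)/2$.
\begin{itemize}
\item If $|S|\le p_x$, perform the \emph{left test} at $x$, which passes when $S\subseteq P_x$. If it passes, set $b=x$.
\item If $|S|>p_x$, perform the \emph{right test} at $x$, which passes when $S\supseteq P_x$. If it passes, set $a=x$.
\end{itemize}
If the test in step $j$ fails, stop and return $j$. If all tests pass, return $d+1$.

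At the start of step $j$ we have $P_a\subseteq S\subseteq P_b$, and $x$ is the only multiple of $2^{d-j}$ strictly between $a$ and $b$. The test fails exactly when $S$ is incomparable with $P_x$. So the walk returns $\lev(S)$. Note also that $x$ determines $j$, $a$ and $b$.

During a run of $\Alg$, we maintain two sets for each $x$. The set $A_x$ is the union of the earlier queries that passed a left test at $x$, and is initially empty. The set $B_x$ is the intersection of those that passed a right test at $x$, and is initially $V$.

\begin{definition}[Routine test and surprise]
A left test of $S$ at $x$ is \emph{routine} if $S\subseteq A_x$. A right test is \emph{routine} if $S\supseteq B_x$. A \emph{surprise} is a test that passes and is not routine.
\end{definition}

Since $A_x\subseteq P_x\subseteq B_x$, routine tests always pass.

\begin{claim}\label{clm:surprise}
For every $\xi$, the run of $\Alg$ on $f_\xi$ has at most $2N$ surprises.
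\end{claim}

\begin{proof}
Fix $x$, with its $j$, $a$ and $b$. A surprise in a left test at $x$ strictly enlarges $A_x$. Afterwards $P_a\subseteq A_x\subseteq P_x$, because the query contains $P_a$. So there are at most $p_x-p_a+1$ such surprises. Likewise, a surprise in a right test strictly shrinks $B_x$ and leaves it in $[P_x,P_b]$, so there are at most $p_b-p_x+1$ of those.

For each $j$, the differences $p_b-p_a$ sum to $n$. The total is therefore at most $nd+2K\le2N$.
\end{proof}

\subsubsection{The \WEVAL\ oracle}

An \emph{advice word} is a sequence of nonnegative integers
\[
\omega=(\hat p_0,\dots,\hat p_K;\ u_1,\dots,u_q)\qquad\text{with}\qquad \hat p_x\le n\ \text{ for all }x,\qquad \sum_t u_t\le2N.
\]
The number of advice words is
\begin{equation}\label{eq:count}
(n+1)^{K+1}\binom{2N+q}{q}\ \le\ (n+1)^{\sqrt n+1}\,(3e/\delta)^{\delta N}.
\end{equation}

\begin{definition}[\WEVAL\ query model]
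The oracle $\WEVAL_\omega$ answers the $t$-th query $S$ as follows.
\begin{enumerate}
\item It carries out the walk with $\hat p_x$ in place of $p_x$, and declares the outcomes of the tests without looking at $\xi$. Routine tests pass. The first $u_t$ tests that are not routine pass, and the next such test, if any, fails. The sets $A_x$ and $B_x$ are maintained according to the declared outcomes. The value $j$ returned by the walk is the \emph{declared level} of $S$.
\item If $j=d+1$, it answers $0$. Otherwise it answers $\lfloor M_j(4n^2+\xi_j(S))\rfloor-|S|^2$.
\end{enumerate}
\end{definition}

At the end of a run of $\Alg$ with $\WEVAL_\omega$, we form a guess $s^\omega\in\{-1,0,1\}^{[d]\times V}$. Let $\hat P_x$ be the first query of size $\hat p_x$ and declared level $d+1$, if there is one. For each $v$, take the least $x$ such that $\hat P_x$ and $\hat P_{x+1}$ are both defined and $v\in\hat P_{x+1}\setminus\hat P_x$. Set $s^\omega_{j,v}=1$ if the $j$-th most significant of the $d$ bits of $x$ is $1$, and $s^\omega_{j,v}=-1$ otherwise. If there is no such $x$, set $s^\omega_{j,v}=0$ for all $j$.

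\begin{claim}\label{clm:cover}
If $\Bad(\Alg,\xi)$ holds, then $s^\omega$ is a correct guess for $\xi$ for some advice word $\omega$.
\end{claim}

\begin{proof}
Take $\hat p_x=p_x$, and let $u_t$ be the number of surprises in the $t$-th query of the true run. This is an advice word by Claim~\ref{clm:surprise}. By induction on $t$, the run with $\WEVAL_\omega$ has the same queries, test outcomes and answers as the true run.

A query of level $d+1$ and size $p_x$ is comparable with $P_x$, and so it equals $P_x$. Thus $\hat P_x$ is defined exactly when $P_x$ is queried, and then $\hat P_x=P_x$. It follows that $s^\omega$ gives the $d$ true signs of each located element and is zero elsewhere. It has at least $dn/2=N/2$ nonzero entries.
\end{proof}

\subsubsection{The union bound}

For a fixed $\omega$, the guess $s^\omega$ is the output of a deterministic procedure. Its only access to $\xi$ is through at most $q$ adaptive measurements, each of the form $\xi_j(S)$. Lemma~\ref{lem:gauss}, Claim~\ref{clm:cover} and~\eqref{eq:count} give
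\[
\Pr[\Bad(\Alg,\xi)]\ \le\ 4(n+1)^{\sqrt n+1}\,(6e/\delta)^{\delta N}\,e^{-N/4096}.
\]
We have $\delta\ln(6e/\delta)<2\cdot10^{-5}$ and $4(n+1)^{\sqrt n+1}=e^{o(N)}$. So the right side is at most $e^{-N/10^4}$.\qed

\section{$\Omega(n\sqrt{\log n})$ lower bound for Polynomially Bounded Functions}\label{sec:range}

To prove Theorem~\ref{thm:range}, we join many small instances so that a query can enter only one of them.

\subsection{Joining small instances}

Let $m=\min\{n,\lfloor2^{\sqrt{\log M}/4}\rfloor\}$ and $r=\lfloor n/m\rfloor$. Since $M\ge n^3$, the number $m$ tends to infinity with $n$. We use $rm$ elements, split into known groups $V_1,\dots,V_r$ of size $m$. The function ignores the remaining elements. Write $V_{<i}=V_1\cup\dots\cup V_{i-1}$.

On each $V_i$, take an independent \NO\ instance $g_i$ from Section~\ref{sec:main}, with $m$ in place of $n$ and conditioned on being typical. Denote its chain by $(P^i_x)_x$. By Lemma~\ref{lem:sub}, we have $g_i(\emptyset)=g_i(V_i)=0$ and $0\le g_i\le G$, where
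\[
G=5m^{5\lfloor(\log m)/2\rfloor+2}\ \le\ 2^{3\log^2m}\ \le\ M^{3/16}.
\]
Let $c(S)$ be the number of pairs $(u,v)$ such that $u\in S$, $v\notin S$, and $u$ is in a later group than $v$. If $c(S)=0$, then $S$ contains a nonempty proper part of at most one group. Define
\[
F(S)=\begin{cases}\sum_i g_i(S\cap V_i)&\text{if }c(S)=0,\\ G\,(3c(S)+1)&\text{if }c(S)>0.\end{cases}
\]
Then $0\le F\le Gn^2\le M$. We call the sets $V_{<i}\cup P^i_x$ \emph{targets}. Both $c$ and $F$ vanish on every target.

\begin{lemma}\label{lem:join}
The function $F$ is submodular, and it stays so when its value at any one target is lowered to $-1$.
\end{lemma}

\begin{proof}
Let $S,T$ be incomparable. We show that $\Delta_F(S,T)\ge0$, and that $\Delta_F(S,T)\ge1$ if $S$ or $T$ is a target.

Write $F=3Gc+H$. Then $0\le H\le G$, and $H=G$ wherever $c>0$. Since $c$ is a directed cut function, $\Delta_c(S,T)$ is the number of pairs in $(S\setminus T)\times(T\setminus S)$ whose elements lie in different groups. If there is such a pair, then $\Delta_F(S,T)\ge3G-2G\ge1$.

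Otherwise, $S\setminus T$ and $T\setminus S$ lie in a single group $V_i$. Then $S$ and $T$ agree outside $V_i$, and each contains a nonempty proper part of $V_i$. There are two cases.
\begin{enumerate}
\item If $S\setminus V_i=V_{<i}$, then $\Delta_F(S,T)=\Delta_{g_i}(S\cap V_i,T\cap V_i)$. Any target among $S,T$ has the form $V_{<i}\cup P^i_x$, so Lemma~\ref{lem:sub} gives both inequalities.
\item If $S\setminus V_i\ne V_{<i}$, then both sets miss an element of an earlier group or both contain an element of a later group. Hence $c(S),c(T)>0$. Neither set is a target, and $\Delta_F(S,T)=\Delta_H(S,T)\ge2G-2G=0$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:range}}

Suppose that an algorithm uses $q$ queries, and run it six times on $F$. By Lemma~\ref{lem:join} and the argument for Theorem~\ref{thm:main}, each target is queried with probability at least $0.9$, for every choice of $g_1,\dots,g_r$.

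Say that a query $S$ \emph{enters} group $i$ if $c(S)=0$ and $\emptyset\ne S\cap V_i\ne V_i$. Its answer is then $g_i(S\cap V_i)$. The answers to all other queries do not depend on $g_i$. Let $Q_i$ be the number of queries that enter group $i$, so that $\sum_iQ_i\le6q$.

We obtain a chain finder for $g_i$ by drawing the other functions ourselves, simulating the six runs, and also querying $\emptyset$ and $V_i$. Lemma~\ref{lem:finder} gives $\E[Q_i]+2=\Omega(m\log m)$. Summing over $i$ gives $q=\Omega(rm\log m)=\Omega(n\log m)$, which is the claimed bound.\qed

\section{$\Omega(\log\log n)$ lower bound in the \CE\ model}\label{sec:support}

In this section we prove Theorem~\ref{thm:support}. Consider a correct algorithm that makes $q\le n$ queries.

\subsection{Distribution over the instances}

Let $k=\lfloor\log_8n\rfloor$, and choose $s$ uniformly from $\{8,8^2,\dots,8^k\}$. Let $U_2,\dots,U_n$ be independent and uniform in $[1,2]$. For $0<\eta\le1/10$, set
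\[
D(i)=\eta^iU_i\quad(2\le i\le s),\qquad D(i)=0\quad(i>s),\qquad D(1)=1-\sum_{i\ge2}D(i).
\]
The support size is $s$, and an estimate within a factor $2$ identifies it. We will let $\eta$ tend to $0$ with $n$ fixed.

Let $w=(D(2),\dots,D(n))$. The mass of any set is determined by one measurement of $w$ with coefficients in $\{0,1\}$; if the set contains $1$, we measure its complement. When $D(S)>0$, a conditional sample from $S$ is $\min S$, except with probability $O(\eta)$. So, at a loss of $O(q\eta)$ in success probability, we can answer each query by measuring $D(S)$ and $D(\min S)$. After fixing its coins, the algorithm is deterministic and makes at most $2q$ such measurements.

\subsection{The weaker oracle}

The \emph{pivot} of a nonzero vector is the index of its first nonzero entry. Reduce each new measurement vector against the earlier reduced vectors, until it is zero or has a new pivot. If it is zero, its answer is already known and we skip it. Otherwise scale it so that its pivot entry is $1$.

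Let $r_t$ be the $t$-th vector obtained in this way, let $i_t$ be its pivot, and let $y_t=\eta^{-i_t}\langle r_t,w\rangle$. The sequence $y=(y_1,y_2,\dots)$ determines the run, and $r_t$ is determined by $y_1,\dots,y_{t-1}$. If $i_t>s$, then $y_t=0$. Otherwise
\begin{equation}\label{eq:y}
y_t=U_{i_t}+\sum_{i_t<i\le s}r_t(i)\,\eta^{i-i_t}U_i .
\end{equation}
There are only finitely many sequences of at most $2n$ vectors in $\{0,1\}^{n-1}$. So $|r_t(i)|\le C$ for some $C$ that depends only on $n$, and the sum in~\eqref{eq:y} is at most $\beta=4C\eta$ in absolute value.

The weaker oracle draws independent uniform numbers $U'_1,U'_2,\dots\in[1,2]$ in advance. It sets $y_t=U'_t$ if $i_t\le s$, and $y_t=0$ otherwise.

\begin{lemma}\label{lem:tv}
For every $s$, the distributions of $y$ under the two oracles are within $4q\beta$ in total variation distance.
\end{lemma}

\begin{proof}
Call $y$ \emph{interior} if all its nonzero entries lie in $[1+\beta,2-\beta]$. Under the weaker oracle, this has probability at least $1-4q\beta$. It suffices to show that the two distributions agree on interior sequences.

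Partition the sequences $y$ into finitely many classes, according to the list $(r_1,r_2,\dots)$ that they generate. The adaptive run produces a given $y$ in a class exactly when the fixed list of that class has answers $y$. So it is enough to compare the two oracles on a fixed list.

Under both oracles, the entries with $i_t>s$ are zero. Under the weaker oracle, the other entries have joint density $1$ at interior points. For the true oracle, condition on the $U_i$ whose indices are not pivots. Then~\eqref{eq:y} is an affine map of the pivot variables. When these are ordered by index, the map is triangular with unit diagonal, so it preserves volume. Solving from the largest pivot downward shows that the preimage of an interior point has all its coordinates in $[1,2]$. Hence the density at that point is again $1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:support}}

The numbers $U'_t$ are independent of $s$. Once they are fixed, the run with the weaker oracle follows a binary decision tree of depth at most $2q$, which branches on whether $i_t\le s$. Each leaf is correct for at most one value of $s$, so the run succeeds with probability at most $4^q/k$. By Lemma~\ref{lem:tv},
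\[
2/3\ \le\ 4^q/k+4q\beta+O(q\eta).
\]
Letting $\eta\to0$ gives $q\ge\frac12\log\log n-O(1)$.\qed

\section{Conclusion}\label{sec:conclusion}

We have shown that randomization does not bring the query complexity of SFM down to $O(n)$, even for polynomially bounded integer functions. The gap between $n\log n$ and $n^2\log n$ remains.

Our argument charges the algorithm for learning the order of the elements along one chain. Such an order has only $O(n\log n)$ bits. A stronger bound from a hidden chain would therefore need instances on which an average query reveals $o(1)$ bits about it. This leaves the following question, which to our knowledge is open even for deterministic algorithms.

\begin{center}
\textbf{Does submodular function minimization need $n^{1+c}$ queries for some constant $c>0$?}
\end{center}

We also do not know whether $\Omega(n\log n)$ holds for polynomially bounded values, or for minimum $s$--$t$ cut with cut queries.

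\begin{thebibliography}{99}

\bibitem{AFL} T. Adar, E. Fischer, and A. Levi. Optimal mass estimation in the conditional sampling model. arXiv:2503.12518, 2025.

\bibitem{AADDLM} P. Afshani, M. Agrawal, B. Doerr, C. Doerr, K. G. Larsen, and K. Mehlhorn. The query complexity of a permutation-based variant of Mastermind. \emph{Discrete Applied Mathematics}, 2019.

\bibitem{ACD} E. Arias-Castro, E. J. Cand\`es, and M. A. Davenport. On the fundamental limits of adaptive sensing. \emph{IEEE Transactions on Information Theory}, 2013.

\bibitem{ALS} B. Axelrod, Y. P. Liu, and A. Sidford. Near-optimal approximate discrete and continuous submodular function minimization. In \emph{SODA}, 2020.

\bibitem{BS} E. Balkanski and Y. Singer. A lower bound for parallel submodular minimization. In \emph{STOC}, 2020.

\bibitem{CChK} D. Chakrabarty, Y. Chen, and S. Khanna. A polynomial lower bound on the number of rounds for parallel submodular function minimization. In \emph{FOCS}, 2021.

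\bibitem{CGJS} D. Chakrabarty, A. Graur, H. Jiang, and A. Sidford. Improved lower bounds for submodular function minimization. In \emph{FOCS}, 2022.

\bibitem{CLSW} D. Chakrabarty, Y. T. Lee, A. Sidford, and S. C. Wong. Subquadratic submodular function minimization. In \emph{STOC}, 2017.

\bibitem{CCK} D. Chakraborty, S. Chakraborty, and G. Kumar. Tight lower bound on equivalence testing in conditional sampling model. In \emph{SODA}, 2024. arXiv:2308.11558.

\bibitem{CKM} D. Chakraborty, G. Kumar, and K. S. Meel. Support size estimation: The power of conditioning. In \emph{MFCS}, 2023. arXiv:2211.11967.

\bibitem{FJOPS} M. Falahatgar, A. Jafarpour, A. Orlitsky, V. Pichapati, and A. T. Suresh. Estimating the number of defectives with group testing. In \emph{ISIT}, 2016.

\bibitem{GPRW} A. Graur, T. Pollner, V. Ramaswamy, and S. M. Weinberg. New query lower bounds for submodular function minimization. In \emph{ITCS}, 2020.

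\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz, and A. Schrijver. The ellipsoid method and its consequences in combinatorial optimization. \emph{Combinatorica}, 1981.

\bibitem{Harvey} N. J. A. Harvey. \emph{Matchings, Matroids and Submodular Functions}. PhD thesis, MIT, 2008.

\bibitem{Jiang} H. Jiang. Minimizing convex functions with rational minimizers. \emph{Journal of the ACM}, 2022.

\bibitem{LSW} Y. T. Lee, A. Sidford, and S. C. Wong. A faster cutting plane method and its implications for combinatorial and convex optimization. In \emph{FOCS}, 2015.

\bibitem{PW} E. Price and D. P. Woodruff. Lower bounds for adaptive sparse recovery. In \emph{SODA}, 2013. arXiv:1205.3518.

\end{thebibliography}
\end{document}
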